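\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Algebraic numbers of unbounded degree]{On approximation of $p$-adic and real
numbers by algebraic numbers of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

Throughout, $K$ is $\QQ_p$ or $\RR$, $|\cdot|$ is its absolute value and $\HH^s$ is
$s$-dimensional Hausdorff measure on $K$. We put
$$
(q,\pi,\chi)=(p,p,0)\ \text{ if }K=\QQ_p,\qquad (q,\pi,\chi)=(2,\tfrac12,1)\ \text{ if }K=\RR,
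$$
and take logarithms to base $q$. For $0<\theta<1$ let
$K_\theta=\{\xi\in K:\theta\le|\xi|\le1\}$. The height $H(P)$ of $P\in\ZZ[x]$ is the
largest modulus of its coefficients, and $\P(n,H)$ is the set of $P\in\ZZ[x]$ with
$\deg P\le n$ and $H(P)\le H$. We always assume $n\ge1$ and write $N=n+1$. Both
$X\ll Y$ and $X=O(Y)$ mean that $|X|$ is at most a constant times $Y$.

For a fixed degree $n$, the size of $|P(\xi)|$ at almost every $\xi$ is well
understood. Sprind\v zuk \cite{Sp69} found the exponent. The exact Khintchine type
criterion is due to Bernik \cite{Bk89} and Beresnevich \cite{Be99} for $\RR$, and to
Beresnevich, Bernik and Kovalevskaya \cite{BBK} for $\QQ_p$. Bernik \cite{Bk83}
computed the Hausdorff dimension of the exceptional sets; see \cite{BD} for $\QQ_p$.
For Hausdorff measures on $\RR$ the divergence case was proved in \cite{BDV}. The
convergence case was treated for $n=2$ by Hussain \cite{Hs} and Huang \cite{Hu}, and
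in part for $n=3$ by Pezzoni \cite{Pe}.

Much less is known when the degree grows, a question raised by Sprind\v zuk
\cite{Sp62}. It was studied by Chudnovsky \cite{Ch} and Amoroso \cite{Am}, among
others; see \cite[Chapter~8]{Bu}. Estimates of resultants and discriminants lead to
bounds of the shape $|P(\xi)|>(nH)^{-cn}$, whereas the number of polynomials suggests
the threshold $(2H+1)^{-n-1}$. For $H=1$, Benjamini and Solomyak \cite{BS} reached
this threshold on the interval $[\frac12,0.668]$. Hochman \cite{Ho} obtained an
exponential lower bound, with a rate depending on $\xi$, outside a subset of $(0,1)$
of dimension zero.

In this paper we prove that the convergence criterion holds for all degrees at once
and for every measure $\HH^s$. There is no loss in the degree, and the height has
only to exceed a constant independent of $n$.

\begin{theorem}\label{t1}
Let $0<s\le1$ and $0<\theta<1$. The following holds for every integer $H_0$ larger
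than a constant depending only on $K,s,\theta$. Let $\Psi(n,H)\ge0$ be
non-increasing in $H$ and suppose that
\begin{equation}\label{sum}
\sum_{n=1}^\infty\ \sum_{H=H_0}^\infty\big((2H+1)^{n+1}-(2H-1)^{n+1}\big)\,\Psi(n,H)^s<\infty .
\end{equation}
Then for $\HH^s$-almost every $\xi\in K_\theta$ there are only finitely many pairs of
integers $(n,H)$, $H\ge H_0$, for which
\begin{equation}\label{ineq}
|P(\xi)|<H^\chi\,\Psi(n,H)
\end{equation}
has a non-zero solution $P\in\P(n,H)$.
\end{theorem}

The coefficient in \eqref{sum} is the number of polynomials of degree at most $n$ and
height exactly $H$. The polynomials $x^n$ show that $H_0$ must depend on $\theta$.
The case $|\xi|>1$ is covered by passing to $x^nP(1/x)$. Taking $\Psi$ supported on
one degree gives the convergence parts of \cite{Bk89,BBK}, and also their analogues
for $\HH^s$ in every degree. Taking $\Psi^{-s}=n^3(2H+1)^{n+1}\log^2H$ gives a
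transcendence measure.

\begin{corollary}\label{c1}
For $\HH^s$-almost every $\xi\in K_\theta$ there is $c(\xi)>0$ such that
$$
|P(\xi)|\ge c(\xi)\,H^\chi\big(n^3(2H+1)^{n+1}\log^2H\big)^{-1/s}
$$
for all $n\ge1$, all integers $H\ge H_0$ and all non-zero $P\in\P(n,H)$.
\end{corollary}

Smaller heights are included, since $\P(n,H)\subset\P(n,H_0)$ for $H\le H_0$. For
instance, the $2^{n+1}$ sums $\sum_{j\le n}\pm\xi^j$ are $\gg_\xi C^{-n}$ apart for
$\HH^s$-almost every $\xi\in(\frac12,1)$ and for $\HH^s$-almost every $p$-adic unit
$\xi$. Here $C$ depends only on $K$ and $s$. We do not obtain the sharp base $2H+1$
for $H<H_0$.

In the opposite direction we have the following result on algebraic numbers. By
counting polynomials, it is best possible apart from the value of $C$ and the
logarithm.

\begin{theorem}\label{t2}
There are $C=C(K)$ and $H_1=H_1(K,\theta)$ with the following property. For almost
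every $\xi\in K_\theta$ and all but finitely many pairs of integers $(n,H)$ with
$H\ge H_1$, some non-zero $P\in\P(n,H)$ has a root $\alpha\in K$ with
$$
|\xi-\alpha|\le(C/H)^{n+1}(\log H)^{19}.
$$
\end{theorem}

Together these give Bernik's dimension formula with no restriction on the degrees.

\begin{theorem}\label{t3}
Let $w\ge1$ and let $(n_j,H_j)$ be any sequence of pairs of positive integers with
$H_j\to\infty$. Consider the $\xi\in K$, $|\xi|\le1$, such that for infinitely many $j$
the inequality $|P(\xi)|<H_j^{\chi-w(n_j+1)}$ has a non-zero solution
$P\in\P(n_j,H_j)$. This set has Hausdorff dimension $1/w$.
\end{theorem}

As in \cite{Sp69,BBK}, the difficulty lies in polynomials with several roots close to
$\xi$. We treat them by addition rather than by resultants. Near a cluster of $k$
roots a polynomial resembles $c(x-\xi)^k$, and sums of such polynomials are governed
by power sums of the points $\xi$. If clusters occur near many points, there are
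therefore very many distinct sums of $t$ polynomials. But these sums all lie in
$\P(n,tH)$. The count of power sums adapts Linnik's lemma from Vinogradov's method
\cite{Li}. The passage to a regular tree is a device used by Bourgain \cite{Bo}.
Discriminants are needed only at coarse scales, in Section~6.

\section{\bf Reduction of Theorem~\ref{t1}}

A {\em cell of level}\/ $l\in\ZZ_{\ge0}$ is a coset of $p^l\ZZ_p$ in $\ZZ_p$, or a
half-open dyadic interval of length $2^{-l}$ in $[0,1)$. Fix a cell
$K_0\subset K_\theta$ of level $r_1\ge1$. If $K=\RR$ we require its distance from $1$
to be at least $3\cdot2^{-r_1}$. Up to a countable set, and up to the symmetry
$\xi\mapsto-\xi$, countably many such cells cover $K_\theta$. Let $\nu$ be a Borel
probability measure on $K_0$ with
\begin{equation}\label{fr}
\nu(B)\ll q^{-sl}\quad\text{for every cell $B$ of level $l$.}
\end{equation}

For $P\in K[x]$ write $P(\xi+z)=\sum_jc_j(P,\xi)z^j$. For real $r$ put
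$$
\|P\|_{\xi,r}=\max_j|c_j(P,\xi)|\,q^{-jr}.
$$
If $P\ne0$, the least index $k(r)$ attaining the maximum is called the {\em slope}\/
of $(P,\xi)$ at level $r$. It is non-increasing in $r$, and it is the right
derivative of $-\log\|P\|_{\xi,r}$. Cauchy's inequalities, or the ultrametric
inequality, give
\begin{equation}\label{move}
\|P\|_{\xi',r}\le2\|P\|_{\xi,r-2}\qquad\text{if }|\xi-\xi'|\le q^{-r}.
\end{equation}
For a non-zero $P\in\P(n,H)$ and $\xi\in K_0$ put
$$
U_r=\chi\log H-\log\|P\|_{\xi,r}.
$$
This is a concave non-decreasing function of $r$, and $U_{r_1}\ge-O(1)$ uniformly in
$n$ and $H$. Suppose $\xi$ is transcendental. The {\em type}\/ of $(P,\xi)$ is the pair
$(r,u)$, where $r$ is the least integer $\ge r_1$ with $k(r)\le1$, and
$u=\lfloor U_r\rfloor$. The slope is at least $2$ on $(r_1,r-1)$, so
\begin{equation}\label{u2r}
u\ge2r-O(1).
\end{equation}

\begin{proposition}\label{p1}
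There is $H_0(K,s,\theta)$ with the following property. Given $K_0$ and $\nu$, there
are Borel sets $\Omega_1,\Omega_2,\dots\subset K_0$ of transcendental numbers whose
union has full $\nu$-measure, such that for each $\Omega=\Omega_i$
$$
\nu\big\{\xi\in\Omega:\ |P(\xi)|<\delta H^\chi\text{ for some $P\in\P(n,H)\setminus\{0\}$
with }\lfloor U_r\rfloor=u\big\}\ll(2H+1)^N\delta^sq^{-su/6}.
$$
Here $(r,\lfloor U_r\rfloor)$ is the type of $(P,\xi)$. The implied constant does not
depend on $n\ge1$, on the integer $H\ge H_0$, on $\delta>0$ or on $u\in\ZZ$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t1} modulo Proposition~\ref{p1}]
Suppose that the exceptional set, which is Borel, has positive $\HH^s$-measure. By
Frostman's lemma (see \cite{Hw}) it carries a probability measure $\nu$ satisfying
\eqref{fr}, on some $K_0$.

For each $n$ put $G_0=H_0$ and $G_{i+1}=G_i+\lceil G_i/N\rceil$. If \eqref{ineq} is
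soluble for some $H\in[G_i,G_{i+1})$, then so is
$$
|P(\xi)|<H'^\chi\,\Psi(n,G_i),\qquad P\in\P(n,H')\setminus\{0\},\qquad H'=G_{i+1}-1 .
$$
We have $(2H'+1)^N\le e(2G_i+1)^N$. Sum Proposition~\ref{p1} over $u\ge-O(1)$. The
points of $\Omega$ in question then have measure $\ll(2G_i+1)^N\Psi(n,G_i)^s$.

The number of polynomials of degree at most $n$ with height in $(G_{i-1},G_i]$ is
$\gg(2G_i+1)^N$, uniformly in $n$. This holds also for $i=0$, with $G_{-1}=H_0-1$ and
a constant depending on $H_0$. By monotonicity and \eqref{sum}, our bounds are
summable over $n$ and $i$. By the Borel--Cantelli lemma the exceptional set meets each
$\Omega$ in a $\nu$-null set, a contradiction.
\end{proof}

\section{\bf Reduction of Theorems~\ref{t2} and \ref{t3}}

\begin{lemma}\label{l1}
Let $(P,\xi)$ have type $(r,u)$, let $|P(\xi)|<\delta H^\chi$ and let
$\delta q^{u+1}\le\frac18$. Then $|P'(\xi)|>q^{r-u-1}H^\chi$ and
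$$
|P(z)-P(\xi)-P'(\xi)(z-\xi)|\le\tfrac13|P'(\xi)|\,|z-\xi|\qquad(|z-\xi|\le\tfrac14q^{-r}).
$$
Moreover $P$ has a root $\alpha\in K$ with $|\xi-\alpha|\le2\delta q^{u+1-r}$.
\end{lemma}

\begin{proof}
We have $|c_0|<q^{-u-1}H^\chi<\|P\|_{\xi,r}$, so $k(r)=1$. Thus
$|c_1|q^{-r}=\|P\|_{\xi,r}$ and $|c_j|\le|c_1|q^{(j-1)r}$ for $j\ge2$. This gives the
two inequalities. The root comes from Hensel's lemma or the intermediate value
theorem.
\end{proof}

When $H\in\{1,q,q^2,\dots\}$ we write $T=N\log(qH)$. Summing over $n$ and over these
$H$, we have $\sum T^{-3}<\infty$.

\begin{proof}[Proof of Theorem~\ref{t2} modulo Proposition~\ref{p1}]
Take $s=1$ and let $\nu$ be the normalised Haar measure on $K_0$. Let
$H\ge\max(H_0,3^7,q)$ be a power of $q$. By the box principle, for each $\xi\in K_0$
there is a non-zero $P\in\P(n,H)$ with $|P(\xi)|<\delta H^\chi$, where
$\delta=C_0H^{-N}$ and $C_0=C_0(K_0)$.

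By Proposition~\ref{p1}, the $\xi\in\Omega$ for which such a $P$ has
$u>6\log(3^NT^3)$ form a set of measure $\ll T^{-3}$. So for almost every $\xi$ and
all large $T$ we have $\delta q^u\le C_0(3^6/H)^NT^{18}$. The right side tends to $0$
as $T\to\infty$. Lemma~\ref{l1} now gives a root with
$|\xi-\alpha|\le(3^6/H)^NT^{19}$ for large $T$. Rounding an arbitrary $H$ down to a
power of $q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3} modulo Theorems~\ref{t1} and \ref{t2}]
Let $1/w<s\le1$. The series \eqref{sum} converges for $\Psi=H^{-wN}$ when $H_0$ is
large. Letting $\theta\to0$ we see that the dimension is at most $1/w$.

For the lower bound we use the Mass Transference Principle \cite[Theorem~3]{BV} in
$X=\{|x|\le1\}$. It says that if $0<s<1$, $\rho_i\to0$, and almost every point of $X$
lies in infinitely many balls $B(\alpha_i,\rho_i^s)$, then
$\limsup B(\alpha_i,\rho_i)$ has dimension at least $s$.

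Fix a small $\ve>0$ and put $N_j=n_j+1$. By Theorem~\ref{t2}, for almost every point
of $X$ and all large $j$ there is a root $\alpha\in X$ of a non-zero
$P\in\P(n_j,H_j)$ within $H_j^{-(1-\ve)N_j}$ of that point. If $x\in X$ and
$|x-\alpha|\le H_j^{-(w+\ve)N_j}$, then for large $j$
$$
|P(x)|\le N_j^2H_j^\chi|x-\alpha|<H_j^{\chi-wN_j}.
$$
Hence the dimension is at least $(1-\ve)/(w+\ve)$.
\end{proof}

\section{\bf Reduction of Proposition~\ref{p1}}

We deduce Proposition~\ref{p1} from the following two statements.

\begin{proposition}\label{p2}
Let $\sigma=3s/4$. There is $C_1=C_1(K,s,\theta)\ge1$ such that, given $K_0$ and $\nu$,
for $\nu$-almost every $\xi$ there is $C(\xi)$ with
\begin{equation}\label{key}
\sigma(2U_r-r)\le N\log(C_1H)+C(\xi)
\end{equation}
for all $n\ge1$, all real $H\ge1$, all non-zero $P\in\P(n,H)$ and all $r\ge r_1$.
\end{proposition}

For a set $\A$ of polynomials, $t\A$ denotes the set of sums of $t$ elements of $\A$,
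repetitions being allowed.

\begin{proposition}\label{p3}
Let $\kappa\ge2$ and $1/\eta\ge2$ be integers and put $t=(10\kappa/\eta)^{2/\eta+1}$.
Let $S\ge t^4$, $0\le R\le S$ and $1\le k_0\le\kappa$ be integers. Let
$0<\sigma\le1$, $E\ge0$, $W>0$ and $D\in\RR$. Let $B_0$ be a cell of level $r_0$ and
let $\A$ be a finite set of non-zero polynomials over $K$. Suppose that $\omega$ is a
probability measure on a finite set of pairs $(P,\xi)\in\A\times B_0$ such that
\begin{enumerate}
\item[(i)] the slopes of each pair on $(r_0,r_0+R)$ lie in $[k_0,\kappa]$, and
$\int_{r_0}^{r_0+R}(k(l)-1)\,dl\ge D$;
\item[(ii)] $\omega\{\xi\in B\}\le q^{E-\sigma l}$ for each cell $B$ of level $r_0+l$,
$0\le l\le R$;
\item[(iii)] $\omega\{P=P_0,\ \xi\in B\}\le1/W$ for each $P_0$ and each cell $B$ of
level $r_0+R$;
\item[(iv)] the numbers $\log\|P\|_{\xi,r_0}$ lie in an interval of length $S^3$.
\end{enumerate}
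Put $\gamma=\max(2,k_0/2)$. Then for some $1\le t'\le t$
$$
\log\#(t'\A)\ge\log W+\gamma(\sigma D-\kappa E)-c\kappa^2\eta S,
$$
where $c$ depends only on $q$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p1} modulo Propositions~\ref{p2} and \ref{p3}]
Let $\Omega=\Omega_i$ be the set of $\xi\in K_0$ at which \eqref{key} holds with
$C(\xi)=i$. Its points are transcendental. Let $\R$ be the set of pairs $(P,B)$, where
$P\in\P(n,H)$ is non-zero and $B$ is a cell of level $r$, such that $(P,\xi)$ has type
$(r,u)$ for some $\xi\in B\cap\Omega$. Fix one such $\xi$ for each pair and call it
the {\em witness}. We shall prove that
\begin{equation}\label{pairs}
\#\R\ll(2H+1)^Nq^{-s(u-r)-su/5}.
\end{equation}

Let us see first that this suffices. For $(P,B)\in\R$, consider the $\xi\in B$ such
that $(P,\xi)$ has type $(r,u)$ and $|P(\xi)|<\delta H^\chi$. They form a set of
measure $\ll(\delta q^{u-r})^s$. If $\delta q^{u+1}>\frac18$ this follows from
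\eqref{fr}. Otherwise Lemma~\ref{l1} shows that two such points at distance at most
$\frac14q^{-r}$ are at distance $\ll\delta q^{u-r}$, and \eqref{fr} applies again.
Multiplying by \eqref{pairs} and summing over $r\le u/2+O(1)$ gives the proposition.

By \eqref{u2r}, the bound \eqref{pairs} is trivial for bounded $u$, so let $u$ be
large. Put $\ve=s/100$ and $\kappa=\lceil2/\ve\rceil$. Fix $\eta$ with
$c\kappa^2\eta\le\ve/2$, and let $t$ be as in Proposition~\ref{p3}. Put $C_2=4tC_1$ and
choose $H_0$ with $\ve\log H_0\ge5\log C_2$. This $H_0$ depends only on $K,s,\theta$.
Let
$$
N'=\min\big(N,\lfloor\ve u/\log C_2\rfloor\big)\ge2 .
$$
Fix the coefficients of $x^j$ for all $j\ge N'$. This cuts out a set
$Q\subset\P(n,H)$ with $(2H+1)^{N'}$ elements. Let $\R'$ be the set of pairs in $\R$
with $P\in Q$. Since $2\sigma(u-r)\ge s(u-r)+su/4-O(1)$, it is enough to prove that
\begin{equation}\label{pairs2}
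\#\R'\ll(2H+1)^{N'}q^{3\ve u-2\sigma(u-r)}.
\end{equation}

\smallskip
{\em Counting in one cell.} Let $\xi_1\in\Omega$, $l\ge r_1$, $u'\le u$ and $t'\le t$.
Suppose that some pair of $\R'$ has $U_l\ge u'$ at its witness. We claim that
\begin{equation}\label{fib}
\#\{F\in t'Q:\ \|F\|_{\xi_1,l}\le q^{-u'}H^\chi\}\ll(2H+1)^{N'}q^{\ve u-\sigma(2u'-l)}.
\end{equation}
Define $H'>0$ by $N'\log(C_1H')=\sigma(2u'-l)-i-1$, and put
$m=\lfloor2tH/H'\rfloor+1$. Split $t'Q$ into at most $m^{N'}$ parts according to its
first $N'$ coefficients. If $K=\QQ_p$, use a division of $[-tH,tH]$ into $m$ equal
intervals. If $K=\RR$, use residue classes modulo $m$.

Suppose that two of the polynomials counted in \eqref{fib} lie in one part. Their
difference, divided by $m$ if $K=\RR$, is a non-zero $F\in\P(N'-1,H')$ with
$\|F\|_{\xi_1,l}\le q^{-u'}H'^\chi$. Then $H'\ge1$, and \eqref{key} is violated at
$\xi_1$. So the left side of \eqref{fib} is at most $m^{N'}$.

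Next, $\sigma(2u'-l)\le N'\log(C_1H)+O(1)$. For $N'=N$ this is \eqref{key} at the
witness. For $N'<N$ it holds because $N'\log H\ge2u$. Hence $(H'/H)^{N'}\ll1$ and
$$
m^{N'}\ll(4tH/H')^{N'}\ll(C_2H)^{N'}q^{-\sigma(2u'-l)}.
$$
As $C_2^{N'}\le q^{\ve u}$, this proves \eqref{fib}.

\smallskip
{\em The case $r\le r_2$, where $r_2=\lceil\ve u\rceil$.} In each cell of level $r_2+2$
that meets $\Omega$ choose a point $\xi_1\in\Omega$. By \eqref{move}, a pair whose
witness lies in this cell has $\|P\|_{\xi_1,r_2+2}\le q^{1-u}H^\chi$. Summing
\eqref{fib} over the $O(q^{r_2})$ cells gives
$\#\R'\ll(2H+1)^{N'}q^{3\ve u-2\sigma u}$. This implies \eqref{pairs2}.

\smallskip
{\em The case $r>r_2$.} By concavity, at each witness
$$
k(l)\le(U_l-U_{r_1})/(l-r_1)\le\kappa\qquad(r_2-2\le l\le r).
$$
For a cell $B'$ let $f(B')$ be the number of pairs of $\R'$ with witness in $B'$.
Among the cells $B'$ of levels $l\in[r_2,r-1]$ choose one maximising
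$f(B')q^{\sigma l}$. Call it $B_0$, and its level $r_0$. Then
\begin{equation}\label{stop}
\#\R'\le q^{r_2+\sigma r_0}f(B_0).
\end{equation}
At least $f(B_0)/(2u)$ of the pairs with witness in $B_0$ share a value
$u_0=\lfloor U_{r_0}\rfloor$. Let $\A$ be the set of their polynomials, and let
$\omega$ be the uniform measure on the corresponding pairs (polynomial, witness).
Proposition~\ref{p3} applies with $k_0=1$, $S=u$, $R=r-1-r_0$ and
$$
E=\log(2u),\qquad W=f(B_0)/(2qu),\qquad D=u-u_0-(r-r_0)-\kappa .
$$
Indeed, (ii) follows from the choice of $B_0$, and (iii) holds because a cell of level
$r-1$ contains $q$ cells of level $r$. For large $u$ we obtain
\begin{equation}\label{gain}
\log f(B_0)\le\log\#(t'\A)-2\sigma(u-u_0-r+r_0)+\ve u .
\end{equation}
Take $\xi_1\in B_0\cap\Omega$. By \eqref{move} and the bound for the slopes, every
$F\in t'\A$ has $\|F\|_{\xi_1,r_0}\le2tq^{2\kappa-u_0}H^\chi$. So \eqref{fib}, with
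$l=r_0$ and $u'=u_0-O(1)$, gives
$$
\#(t'\A)\ll(2H+1)^{N'}q^{\ve u-\sigma(2u_0-r_0)}.
$$
When this is combined with \eqref{stop} and \eqref{gain}, the terms in $u_0$ and $r_0$
cancel, and \eqref{pairs2} follows.
\end{proof}

\section{\bf Proof of Proposition~\ref{p3}}

In this section implied constants depend only on $q$. After a substitution
$x\mapsto\xi_*+\pi^{r_0}x$ we may assume that $r_0=0$. Put
$$
J=10\kappa/\eta,\qquad b=\lfloor S/t\rfloor,\qquad L_*=J^{2/\eta}b,\qquad I=\lfloor R/b\rfloor .
$$
Then $b\ge t^2$, $I\le2t$, $\kappa L_*\le\eta S$ and $t\log S\ll\eta S$.

\subsection*{Step 1. A class of similar pairs}
For a given pair, let $x_k$ be the length of the set of $l\in(0,R)$ at which the slope
is at least $k$. By (i), $x_k=R$ for $k\le k_0$, and $\sum_{k=2}^\kappa x_k\ge D$.

Cover $K\setminus\{0\}$ by balls $\{z:|z-c^*|\le q^{-2L_*}|c^*|\}$, using
$O(q^{2L_*})$ balls for each value of $\lfloor\log|z|\rfloor$. Classify the pairs by
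the following data:
\begin{itemize}
\item the integers $\lambda_k=\lfloor x_k\rfloor$, $1\le k\le\kappa$;
\item the set of slopes $k$ that occur on $(0,R)$;
\item for each such $k$, the centre $c_k^*$ of a ball containing $c_k(P,\xi)$.
\end{itemize}
If the slope $k$ occurs, then $\log|c_k|$ is within $\kappa S$ of
$\log\|P\|_{\xi,0}$. By (iv) there are $q^{O(\kappa L_*+\kappa\log S)}=q^{O(\eta S)}$
classes. Fix a class of measure at least $q^{-O(\eta S)}$, and put
$$
\bar k(l)=\#\{k\le\kappa:\ l<\lambda_k\}\qquad(0\le l<R).
$$
This function is non-increasing and at least $k_0$. Every pair in the class has slope
$\bar k(l)$ at each level $l\in(0,R)$ whose distance from all the $\lambda_k$ exceeds
$1$.

\subsection*{Step 2. A regular tree}
We say that a cell {\em meets}\/ a set of pairs if it contains one of their points.
For $i=I-1,\dots,0$ in turn, sort the cells of level $ib$ by the dyadic size of the
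number of their subcells of level $(i+1)b$ that meet the remaining pairs. Keep the
group of largest measure. This leaves a set $Y$ of pairs with
$\omega(Y)\ge q^{-O(\eta S)}$, and numbers $1\le n_i\le q^b$, with the following
property. Each cell of level $ib$ meeting $Y$ has at least $n_i$, and fewer than
$2n_i$, subcells of level $(i+1)b$ meeting $Y$.

Put $h(ib)=\sum_{j<i}\log n_j$. Extend $h$ linearly between these points, and as a
constant beyond $Ib$. Then $h$ is non-decreasing and $1$-Lipschitz. At most
$2^Iq^{h(ib)}$ cells of level $ib$ meet $Y$, so (ii) gives
\begin{equation}\label{hl}
h(l)\ge\sigma l-E-O(\eta S)\qquad(0\le l\le R).
\end{equation}
Likewise, by (iii), some cell of level $Ib$ contains the points of a set
$Y_0\subset Y$ of pairs whose polynomials are all different, where
\begin{equation}\label{Y0}
\log\#Y_0\ge\log W-h(R)-O(\eta S).
\end{equation}
Let $\xi_0$ be the point of a pair in $Y_0$, and let $B(l)$ be the cell of level $l$
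containing $\xi_0$.

\subsection*{Step 3. Choice of levels}
Call a level $ib$, $i<I$, {\em broad}\/ if $n_i\ge4\kappa$. Let $Z(a)$ be the set of
$x\in[0,R)$ within distance $a$ of a broad level. The sets $Z(J^{2j}b)$,
$0\le j\le1/\eta$, increase with $j$. So for some $a=J^{2j}b$ with $j<1/\eta$, the set
$Z(J^2a)\setminus Z(a)$ has length at most $\eta S$. Put $L=Ja$, so that
$\kappa L+b\le J^2a\le L_*$. Define
$$
G(x)=\sum_{i=1}^{\bar k(x)}\big(h(x+iL)-h(x)\big),\qquad g(k)=\tfrac12k(k+1).
$$
Since $\bar k$ is non-increasing, Fubini's theorem gives
$$
\frac1L\int_0^RG(x)\,dx\ge\int_{y\ge\kappa L}g(\bar k(y))\,dh(y)\ge\int_0^Rg(\bar k)\,dh-O(\kappa^2\eta S).
$$

Call $x$ {\em admissible}\/ if $x\in Z(a)$ and its distance from each of
$0,\lambda_1,\dots,\lambda_\kappa$ is at least $4L_*$. The inadmissible points of
$Z(J^2a)$ have total length $O(\eta S)$, and $0\le G\le\kappa^2L$. For
$x\notin Z(J^2a)$, the quantity $G(x)$ involves only increments of $h$ on blocks
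$[ib,(i+1)b]$ with $ib$ not broad. These increments total at most
$I\log(4\kappa)\ll\eta S$. So the inadmissible points contribute $O(\kappa^2\eta S)$
to $\frac1L\int G$. Averaging over the cosets of $L\ZZ$, we find a coset whose set $X$
of admissible points satisfies
\begin{equation}\label{GX}
\sum_{x\in X}G(x)\ge\int_0^Rg(\bar k)\,dh-O(\kappa^2\eta S).
\end{equation}
For each $x\in X$ choose a broad level $l=l(x)$ with $|l-x|\le a$. These levels are at
least $L'=L-2a$ apart, and $L'$ is a multiple of $b$.

\subsection*{Step 4. The summands}
Fix $x\in X$ and write $l=l(x)$, $k=\bar k(x)$ and $b'=(\kappa+2)b$. Note that
$2b'\le L'$ and $l+\kappa L\le Ib$. On $B(l)$ we use the coordinate
$y=(\xi-\xi_0)/\pi^l$, so that $|y|\le1$.

From any family of cells of one level $m$ we can select at least half that are at
mutual distance at least $q^{-m}$. As $l$ is broad, $B(l)$ therefore has $k$ subcells
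of level $l+b$ that meet $Y$ and are, in the coordinate $y$, at distance at least
$q^{-b}$ from each other and from $0$. In the $i$th of them take a cell $C_i$ of level
$l+b'$ meeting $Y$. Using the subcells of $C_i$ of level $l+iL'-b'$, choose a set
$Y_{x,i}\subset Y$ of pairs with points in $C_i$ such that
\begin{equation}\label{sep}
|y-y'|\ge q^{b'-iL'}\quad\text{for distinct pairs of }Y_{x,i}
\end{equation}
and
\begin{equation}\label{size}
\log\#Y_{x,i}\ge h(l+iL'-b')-h(l+b')-1\ge h(x+iL)-h(x)-O(\kappa a).
\end{equation}

Now choose one pair from $Y_0$ and one from each $Y_{x,i}$, where $x\in X$ and
$i\le\bar k(x)$, and add their polynomials. The number $t'$ of summands is at most
$1+\kappa(S/L+1)\le t$.

\subsection*{Step 5. Different choices give different sums}
Keep the notation of Step~4. Let $(P,\xi)\in Y$ with $\xi\in B(l)$. Its slope is $k$
throughout $[l-2L_*,l+2L_*]$, so
$$
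|c_i(P,\xi)|\,q^{-il}\le|c_k(P,\xi)|\,q^{-kl}q^{-2L_*|i-k|}\qquad(i\ge0).
$$
Expanding $P$ about $\xi_0$ we obtain, for $1\le j\le k$,
\begin{equation}\label{jet}
\frac{c_{k-j}(P,\xi_0)}{c_k^*\,\pi^{jl}}=\binom kj(-y)^j+O(2^\kappa q^{-2L_*}).
\end{equation}

Suppose that two choices give the same sum. Assume that they differ in some
$Y_{x,i}$, and take the least such $x$. The summands belonging to smaller elements of
$X$ cancel. The points belonging to larger elements of $X$, or to $Y_0$, lie in
$B(l+L')$. They have $|y|\le q^{-L'}$, so each contributes $O(2^\kappa q^{-jL'})$ to
\eqref{jet}. Let $y_i$ and $y_i'$ be the coordinates of the two points chosen from
$Y_{x,i}$. Since $|\binom kj|\ge2^{-\kappa}$ in $K$, we get
\begin{equation}\label{pow}
\Big|\sum_{i=1}^k(y_i^j-y_i'^{\,j})\Big|\ll t\,4^\kappa q^{-jL'}\qquad(1\le j\le k).
\end{equation}
As $b\ge t^2$, the left side is at most $q^{b-jL'}$.

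Put $d_i=y_i-y_i'$ and let $i_0$ be the least index with $d_{i_0}\ne0$. Write
$y_i^j-y_i'^{\,j}=m_{ij}d_i$, where $m_{ij}=\sum_{e=0}^{j-1}y_i^{e}y_i'^{\,j-1-e}$. As
both points lie in $C_i$, we have $|m_{ij}-jy_i^{j-1}|\le\kappa^2q^{-b'}$.

The matrix $(jy_i^{j-1})_{i_0\le i,j\le k}$ is a Vandermonde matrix multiplied by
diagonal matrices. The $y_i$ are at distance at least $q^{-b}$ from each other and
from $0$. By Lagrange interpolation, the entries of the inverse matrix are at most
$\kappa2^\kappa q^{(\kappa-1)b}$ in absolute value. Hence $(m_{ij})_{i_0\le i,j\le k}$
is invertible too, and its inverse has norm at most $q^{\kappa b}$ with respect to the
maximum norm. The inequalities \eqref{pow} with $j\ge i_0$ now give
$$
|d_{i_0}|\le q^{(\kappa+1)b-i_0L'},
$$
which contradicts \eqref{sep}. So the two choices agree in every $Y_{x,i}$, and then
they agree in $Y_0$ as well.

\subsection*{Step 6. Conclusion}
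The errors in \eqref{size} total $O(\kappa^2a(S/L+1))=O(\kappa^2\eta S)$. By Step~5,
\eqref{Y0} and \eqref{GX},
$$
\log\#(t'\A)\ge\log W+\int_0^R\big(g(\bar k)-1\big)\,dh-O(\kappa^2\eta S).
$$
For $k\ge k_0$ we have $g(k)-1=\frac12(k-1)(k+2)\ge\gamma(k-1)$. Finally, by
\eqref{hl},
$$
\int_0^R(\bar k-1)\,dh=\sum_{k=2}^\kappa h(\lambda_k)\ge\sigma D-\kappa E-O(\kappa\eta S).
$$
Since $\gamma\le\kappa$, the proposition follows.\qed

\section{\bf Auxiliary statements on roots}

Proposition~\ref{p3} is effective only for moderate slopes. Here we show that larger
slopes are confined to an initial range of levels, which contributes little.

Let $M(F)$ be the Mahler measure of $F\in\ZZ[x]$. For $F$ of degree $d\ge1$ put
$\tau(F)=d\log(2dM(F))$. Let $\rho=1$ if $K=\QQ_p$ and $\rho=2^{-r_1}$ if $K=\RR$.
Given $\xi\in K_0$ and $\alpha$ algebraic over $K$, put
$$
w_\alpha=\max\big(0,\ \log(\rho/|\alpha-\xi|)\big).
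$$
The next lemma is a form of Mahler's discriminant inequality \cite{Ma}. For the use of
divided differences compare \cite{Mi}.

\begin{lemma}\label{l2}
Let $F\in\ZZ[x]$ be primitive with distinct roots $\alpha_1,\dots,\alpha_d$, ordered so
that $w_1\ge\dots\ge w_d$, where $w_i=w_{\alpha_i}$. Then
$\sum_i(i-1)w_i\le\tau(F)$.
\end{lemma}

\begin{proof}
Let $\Delta\ne0$ be the discriminant and put $V=\sum(i-1)w_i$. If $K=\QQ_p$, then
$|\Delta|_p\le q^{-2V}$, while $|\Delta|_p^{-1}\le|\Delta|_\infty\le d^dM(F)^{2d-2}$ by
\cite{Ma}.

Let $K=\RR$ and let $\alpha_1,\dots,\alpha_k$ be the roots with $w_i>0$. They lie in
the disc $|z|\le1-2\rho$. In the Vandermonde matrix $(\alpha_i^m)_{0\le m<d}$ replace
the first $k$ rows by the successive divided differences. This removes the factor
$\prod_{i<j\le k}(\alpha_j-\alpha_i)$, of modulus at most $(2\rho)^{k(k-1)/2}q^{-V}$.
By Cauchy's inequalities, a divided difference of order $j$ of $z^m$ at these points
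has modulus at most $(2\rho)^{-j}$. Hadamard's inequality now gives
$1\le|\Delta|^{1/2}\le d^{d/2}M(F)^{d-1}q^{-V}$.
\end{proof}

\begin{lemma}\label{l3}
For all $\xi\in K_0$ outside a set of Hausdorff dimension zero, and all primitive
irreducible $F$, we have $\sum_iw_i\ll_\xi\tau(F)\log(2+\tau(F))$.
\end{lemma}

\begin{proof}
For integers $d$ and $\tau$, let $X(d,\tau)$ be the set of $\xi\in K_0$ such that
$w_\alpha>\tau\log\tau$ for a root $\alpha$ of some primitive irreducible $F$ of degree
$d$ with $\tau(F)\le\tau$. It is empty unless $d\ll\tau$.

Let $\tau$ be large, and let $\xi,\xi'\in X(d,\tau)$ be within $q^{-r_1-6\tau}$ of each
other. The corresponding roots of $F$ and $F'$ both have $w>5\tau$ at $\xi$. Since
$\tau(FF')\le4\tau$, Lemma~\ref{l2}, applied to $F$ or to $FF'$, shows that these roots
coincide. Thus $X(d,\tau)$ is covered by $O(q^{6\tau})$ sets of diameter
$2q^{-\tau\log\tau}$. The points lying in infinitely many $X(d,\tau)$ therefore form a
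set of dimension zero.

At any other transcendental point we have $w_1\ll_\xi\tau(F)\log(2+\tau(F))$. Also
$\sum_{i\ge2}w_i\le\tau(F)$ by Lemma~\ref{l2}.
\end{proof}

From now on $H$ is a power of $q$, $T=N\log(qH)$ and $\Lambda=\log T$. Call
$P\in\P(n,H)$ {\em reduced}\/ if it is primitive and $H(P)>H/q$. For such $P$ we have
$\max_j|c_j(P,\xi)|=1$ if $K=\QQ_p$, and $\max_j|c_j(P,\xi)|\ge2^{-N}H(P)$ if $K=\RR$.
Hence
\begin{equation}\label{triv}
U_r\le N(r+2)\qquad(r\ge0).
\end{equation}

\begin{lemma}\label{l4}
Let $r_*=T\Lambda^{-42}$ and $c_\theta=1+\log(1/\theta)$. For all $\xi\in K_0$ outside a
set of dimension zero, and all $T$ large in terms of $\xi$, every reduced $P$
satisfies
$$
k(r_*)\le\Lambda^{33},\qquad U_{r_*}\le c_\theta N+T/\Lambda .
$$
\end{lemma}

\begin{proof}
Let $\xi$ be a transcendental point as in Lemma~\ref{l3}. Implied constants may depend
on $\xi$ and $K_0$. If $N<\Lambda^{10}$, the lemma follows from $k\le n$ and
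\eqref{triv}. So let $N\ge\Lambda^{10}$ and put $\mu=\log(NH)$. Then
$$
\log M(P)\le\mu\ll T\Lambda^{-10},\qquad N\mu\ll T\Lambda .
$$
Write $P=x^jP_1P_2$, where $P_1$ is a product of cyclotomic polynomials and no root of
$P_2$ is zero or a root of unity. We claim that
\begin{equation}\label{Sig}
\Sigma:=\sum_{P_2(\alpha)=0}\min(r_*,w_\alpha)\ll T\Lambda^{-10},
\end{equation}
where roots are counted with multiplicity.

By Dobrowolski's theorem \cite{Do}, an irreducible factor $F$ of $P_2$ of degree $d$
has $\log M(F)\gg(\log3d)^{-3}$. So $P_2$ has $O(\mu\Lambda^3)$ irreducible factors,
counted with multiplicity. Put $y=\lceil\Lambda^{16}\rceil$. The factors of degree at
most $N/y$ have
$$
\sum\tau(F)\ll(N/y)\mu\Lambda^4\ll T\Lambda^5/y .
$$
By Lemma~\ref{l3} they contribute $O(T\Lambda^6/y)$ to $\Sigma$. There are at most $y$
other factors, and for them $\sum\tau(F)\ll T\Lambda$. By Lemma~\ref{l2} each
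contributes at most $yr_*+\tau(F)/y$. Their total is $O(y^2r_*+T\Lambda/y)$, and
\eqref{Sig} follows.

\smallskip
Let $K=\QQ_p$. Then $U_{r_*}=\sum_{P(\alpha)=0}\min(r_*,w_\alpha)$, and $k(r_*)$ is the
number of roots with $w_\alpha>r_*$. The root $0$ has $w_0\le\log(1/\theta)$. Distinct
roots of unity are at distance at least $1/p$, so at most one of them has
$w_\alpha>1$, and it depends only on $\xi$.

By the theorem of Erd\H os and Tur\'an \cite{ET}, a root of $a_dx^d+\dots+a_0$, where
$a_0a_d\ne0$, has multiplicity at most
$16\big(d\ln(\sum|a_i|_\infty/|a_0a_d|_\infty^{1/2})\big)^{1/2}$. So that root of unity
has multiplicity $O(\sqrt{T\Lambda})$ in $P$. For large $T$ we conclude that
$$
U_{r_*}\le c_\theta N+O(\sqrt{T\Lambda})+\Sigma,\qquad k(r_*)\le\Sigma/r_*\ll\Lambda^{32}.
$$

Let $K=\RR$. Put $P_0=P_1P_2$ and let $m(r)$ be the mean of $\log|P_0|$ on the circle
$|z-\xi|=2^{-r}$. The function $\phi=\mu-\log|P_0|$ is non-negative and superharmonic
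on the unit disc, and $\phi(0)\le\mu$. Its mean over the unit disc is thus at most
$\mu$. So its mean over the disc $|z-\xi|\le\rho$ is at most $\mu/\rho^2$, and so is its
mean over the boundary of that disc. This gives $m(r_1)\ge-O(\mu)$.

Roots of unity have $w_\alpha=0$, so Jensen's formula gives
$m(r_*)\ge m(r_1)-\Sigma$. The mean of $\log|z|$ on a circle about $\xi$ is at least
$\log\xi$. Therefore
$$
\log\|P\|_{\xi,r_*}\ge j\log\xi+m(r_*)-\log N\ge j\log\xi-O(T\Lambda^{-10}),
$$
which gives the bound for $U_{r_*}$. On the other hand, Cauchy's inequalities give
$\log\|P\|_{\xi,r_*/2}\le j\log\xi+\mu+O(1)$. By concavity,
$k(r_*)\le2(U_{r_*}-U_{r_*/2})/r_*\ll\Lambda^{32}$.
\end{proof}

\section{\bf Proof of Proposition~\ref{thm:dummy}}\label{thm:dummy}
\end{document}
```

The heading that closes the block above is a placeholder. Replace it, and the `\end{document}` after it, with the final section and bibliography below.

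```latex
\section{\bf Proof of Proposition~\ref{p2}}

We first treat reduced polynomials, with $T$ large. We use Proposition~\ref{p3} in the
following form.

\begin{lemma}\label{l5}
Let $\kappa,\eta,t,S,R,k_0,\gamma,D$ be as in Proposition~\ref{p3}. Let $r_0\ge r_1$ be
an integer with $r_0\ll T$, and let $S\ge T^{3/4}$. Let $X$ be the set of $\xi\in K_0$
for which some reduced $P$ satisfies condition {\rm(i)} of that proposition. If $T$ is
large and $\nu(X)\ge T^{-6}$, then
\begin{equation}\label{use}
sR+\gamma sD\le N\log(3tH)+2\gamma\kappa(r_0+7\Lambda)+c\kappa^2\eta S .
\end{equation}
\end{lemma}

\begin{proof}
Some cell $B_0$ of level $r_0$ has $\nu(X\cap B_0)\ge T^{-6}q^{-r_0}$. In each cell
$B\subset B_0$ of level $r_0+R$ that meets $X$, choose a point of $X$ and a
corresponding polynomial. Give this pair the weight $\nu(X\cap B)/\nu(X\cap B_0)$. By
\eqref{fr}, conditions (ii) and (iii) hold with $\sigma=s$, $E=r_0+7\Lambda$ and
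$W=q^{sR-E}$. Condition (iv) follows from \eqref{triv}. Finally,
$\#(t'\A)\le(3tH)^N$.
\end{proof}

For each pair $(n,H)$ we shall apply the lemma with $O(T^3)$ choices of the
parameters, and $\sum T^{-3}<\infty$. By the Borel--Cantelli lemma, for $\nu$-almost
every $\xi$ and all large $T$, none of the sets $X$ for which \eqref{use} fails
contains $\xi$. Sets of dimension zero are $\nu$-null, so we may also assume the
conclusion of Lemma~\ref{l4}.

\subsection*{Large slopes}
Let $\ell_\kappa$ be the least $r\ge r_1$ with $k(r)<\kappa$. Fix an integer
$A\ge(64/s)^4$, and then $\eta_0$, with $1/\eta_0\ge2$ an integer, such that
$cA^2\eta_0\le s/64$. Put $\rho_\kappa=C_3T\kappa^{-5/4}$, where $C_3\ge1$ will depend
only on $q$ and $s$. We claim that every reduced $P$ satisfies
\begin{equation}\label{ell}
\ell_\kappa\le\rho_\kappa\qquad\text{for }\kappa\in\{1,A,A^2,\dots\},\ \kappa\le A\Lambda^{33}.
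\end{equation}

We use downward induction. The largest such $\kappa$ exceeds $\Lambda^{33}$, and for it
Lemma~\ref{l4} gives $\ell_\kappa\le r_*\le\rho_\kappa$. Suppose now that
$\ell_{A\kappa}\le\rho_{A\kappa}$ and $\ell_\kappa>\rho_\kappa$. Put
$$
r_0=\lceil\rho_{A\kappa}\rceil,\quad R=\lfloor\rho_\kappa\rfloor-r_0\ge\tfrac12\rho_\kappa,\quad
S=\lceil\rho_\kappa\rceil,\quad D=(\kappa-1)R .
$$
The slopes on $(r_0,r_0+R)$ lie in $[\kappa,A\kappa]$. Apply Lemma~\ref{l5} with
$(A\kappa,\kappa,\eta_0)$ in place of $(\kappa,k_0,\eta)$. This is allowed, because $t$
is at most a fixed power of $\Lambda$ and $S\ge r_*$.

Here $\gamma=\max(2,\kappa/2)$, and the left side of \eqref{use} is at least
$\frac14s\gamma\kappa\rho_\kappa$. By the choice of $A$ and $\eta_0$, each of the last
two terms of \eqref{use} is at most $\frac1{16}s\gamma\kappa\rho_\kappa$. Hence
$$
\tfrac1{16}sC_3T\kappa^{3/4}\le\tfrac18s\gamma\kappa\rho_\kappa\le N\log(3tH)\ll_{q,s}T(1+\log\kappa).
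$$
If $C_3$ is large enough this is false for every $\kappa\ge1$. This proves \eqref{ell}.

\subsection*{Bounded slopes}
Now let $\kappa$ be a large power of $A$, independent of $T$, and put
$r_0=\lceil\rho_\kappa\rceil$. The levels at which the slope lies in
$[\kappa',A\kappa')$ have total length at most $\ell_{\kappa'}$. By Lemma~\ref{l4} and
\eqref{ell},
\begin{equation}\label{U0}
U_{r_0}\le U_{r_*}+\kappa r_0+\sum_{\kappa'}A\kappa'\rho_{\kappa'}\le c_\theta N+O_{q,s}(T\kappa^{-1/4}),
\end{equation}
where $\kappa'$ runs over the powers of $A$ in $[\kappa,\Lambda^{33}]$.

We bound $2U_r-r$ for $r\ge r_1$. Since $U_r$ is constant for $r\ge\ell_1$, we may
assume that $r\le\ell_1\le C_3T$. If $r\le r_0$, then $2U_r-r\le2U_{r_0}$. Otherwise put
$$
R=\lfloor r\rfloor-r_0,\qquad D=\Big\lfloor\int_{r_0}^{r_0+R}(k(l)-1)\,dl\Big\rfloor .
$$
The slopes on $(r_0,r_0+R)$ lie in $[1,\kappa]$, and
$$
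2U_r-r\le2U_{r_0}+R+2D+O(\kappa).
$$
There are $O(T^2)$ possible pairs $(R,D)$. Lemma~\ref{l5}, with $k_0=1$,
$S=\lceil C_3T\rceil$ and a fixed $\eta$, gives
$$
s(R+2D)\le N\log(3tH)+O_{q,s}(T\kappa^{-1/4})+c\kappa^2\eta S .
$$
Choose first $\kappa$ large and then $\eta$ small, in terms of $q$ and $s$. Together
with \eqref{U0} we obtain, in all cases,
$$
s(2U_r-r)\le N\log(3tH)+2c_\theta N+\tfrac14T\le\tfrac54N\log(C_4H),
$$
where $C_4=3tq^{2c_\theta+1}$. Hence $\sigma(2U_r-r)\le N\log(C_4H)$ for reduced $P$ and
large $T$. The remaining values of $T$ involve finitely many polynomials. None of them
vanishes at $\xi$, so they are covered by adding a constant $C(\xi)$.

\subsection*{Arbitrary polynomials}
Let $H\ge1$ be real and let $P\in\P(n,H)$ be non-zero. Write $P=eP_1$, with $e$ a
positive integer and $P_1$ primitive. Let $H_1$ be the power of $q$ for which $P_1$ is
reduced, and put $j=\log(qH/H_1)$. Then $j\ge\log e\ge0$. For both fields, the value of
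$U_r$ for $(P,H)$ exceeds its value for $(P_1,H_1)$ by at most $j$. Since
$2\sigma\le N$,
$$
\sigma(2U_r-r)\le N\log(C_4H_1)+C(\xi)+Nj=N\log(qC_4H)+C(\xi).
$$
This is \eqref{key} with $C_1=qC_4$, which depends only on $K,s,\theta$.\qed

\begin{thebibliography}{99}
\bibitem{Am} F.~Amoroso, Polynomials with high multiplicity, Acta Arith. 56 (1990), 345--364.
\bibitem{BS} I.~Benjamini, B.~Solomyak, Spacings and pair correlations for finite Bernoulli convolutions, Nonlinearity 22 (2009), 381--393.
\bibitem{Be99} V.~Beresnevich, On approximation of real numbers by real algebraic numbers, Acta Arith. 90 (1999), 97--112.
\bibitem{BBK} V.~Beresnevich, V.~Bernik, E.~Kovalevskaya, On approximation of $p$-adic numbers by $p$-adic algebraic numbers, J. Number Theory 111 (2005), 33--56.
\bibitem{BDV} V.~Beresnevich, D.~Dickinson, S.~Velani, Measure theoretic laws for lim sup sets, Mem. Amer. Math. Soc. 179 (2006), no.~846.
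\bibitem{BV} V.~Beresnevich, S.~Velani, A Mass Transference Principle and the Duffin--Schaeffer conjecture for Hausdorff measures, Ann. of Math. 164 (2006), 971--992.
\bibitem{Bk83} V.~Bernik, Application of the Hausdorff dimension in the theory of Diophantine approximations, Acta Arith. 42 (1983), 219--253.
\bibitem{Bk89} V.~Bernik, On the exact order of approximation of zero by values of integral polynomials, Acta Arith. 53 (1989), 17--28.
\bibitem{BD} V.~Bernik, M.~Dodson, Metric Diophantine approximation on manifolds, Cambridge Univ. Press, 1999.
\bibitem{Bo} J.~Bourgain, The discretized sum-product and projection theorems, J. Anal. Math. 112 (2010), 193--236.
\bibitem{Bu} Y.~Bugeaud, Approximation by algebraic numbers, Cambridge Univ. Press, 2004.
\bibitem{Ch} G.~Chudnovsky, Contributions to the theory of transcendental numbers, Amer. Math. Soc., 1984.
\bibitem{Do} E.~Dobrowolski, On a question of Lehmer and the number of irreducible factors of a polynomial, Acta Arith. 34 (1979), 391--401.
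\bibitem{ET} P.~Erd\H os, P.~Tur\'an, On the distribution of roots of polynomials, Ann. of Math. 51 (1950), 105--119.
\bibitem{Ho} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, Ann. of Math. 180 (2014), 773--822.
\bibitem{Hw} J.~Howroyd, On dimension and on the existence of sets of finite positive Hausdorff measure, Proc. London Math. Soc. 70 (1995), 581--604.
\bibitem{Hu} J.-J.~Huang, Hausdorff theory of dual approximation on planar curves, J. Reine Angew. Math. 740 (2018), 63--76.
\bibitem{Hs} M.~Hussain, A Jarn\'\i k type theorem for planar curves: everything about the parabola, Math. Proc. Cambridge Philos. Soc. 159 (2015), 47--60.
\bibitem{Li} Yu.~Linnik, On Weyl's sums, Mat. Sbornik 12 (1943), 28--39.
\bibitem{Ma} K.~Mahler, An inequality for the discriminant of a polynomial, Michigan Math. J. 11 (1964), 257--262.
\bibitem{Mi} M.~Mignotte, On the distance between the roots of a polynomial, Appl. Algebra Engrg. Comm. Comput. 6 (1995), 327--332.
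\bibitem{Pe} A.~Pezzoni, A Jarn\'\i k-type theorem for a problem of approximation by cubic polynomials, arXiv:1809.09742.
\bibitem{Sp62} V.~Sprind\v zuk, On a classification of transcendental numbers, Litovsk. Mat. Sb. 2 (1962), 215--219.
\bibitem{Sp69} V.~Sprind\v zuk, Mahler's problem in metric number theory, Amer. Math. Soc., 1969.
\end{thebibliography}

\end{document}
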